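\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=0.84in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]

\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\setcounter{tocdepth}{1}
\title{Canonical Dimensions of Iwasawa Modules and Nilpotent Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
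\maketitle

\begin{abstract}
\noindent Fix a prime $p$, a field $k$ of characteristic $p$, and a compact $p$-adic Lie group $G$ with Lie algebra $\g$. We attach to each finitely generated $kG$-module a conical subvariety of $\g^*$. When $\g$ is reductive and this variety is nilpotent, we prove that the canonical dimension of the module is exactly half the dimension of the variety. It follows, for every $p$, that the dimension of an admissible Banach representation with an infinitesimal character is half the dimension of a nilpotent orbit. The same holds for every subquotient of the mod $p$ fibre of a $p$-torsion-free family with an infinitesimal character, such as the mod $p$ Hecke eigenspaces of definite unitary groups. The method is to measure the growth of $p^n$-th powers of group elements on the module, and to read the result on the Fargues--Fontaine curve.
\end{abstract}

\tableofcontents

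\section{Introduction}

Throughout, $p$ is any prime, $k$ is a field of characteristic $p$, and $G$ is a compact $p$-adic Lie group with $\Qp$-Lie algebra $\g$. Finitely generated modules over the Iwasawa algebra
\[ kG:=\varprojlim_{U\trianglelefteq_o G}k[G/U] \]
are dual to admissible smooth representations of $G$. The basic measure of the size of such a module $M$ is its \emph{canonical}, or \emph{Gelfand--Kirillov}, dimension $\Dim M$. Our purpose is to compute it geometrically.

\subsection{Background}

The questions on two-sided ideals in \cite[Section 6]{AB} were raised with representation theory in mind. Ardakov \cite{Ard} and Jones \cite{Jones} showed that faithful primes of $kG$ are controlled by the centre when $G$ is $p$-valuable and nilpotent or abelian-by-procyclic, respectively. Such results say that two-sided ideals are scarce, so annihilators in $kG$ can tell us little about a module.

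For real groups, by contrast, the annihilator of an irreducible Harish-Chandra module determines a nilpotent orbit, and the dimension of the module is half the dimension of that orbit \cite{Vogan}. For smooth complex representations of $p$-adic groups, the wave front set plays the same role \cite{MW}. The results known for Iwasawa algebras point to a similar picture. The first is a lower bound, \cite[Theorem A]{AW}:

\begin{theorem}\label{AWthm}
Let $\g$ be split semisimple, and let $p$ be odd and very good for $\g$. The canonical dimension of an infinite dimensional admissible Banach representation of $G$ is at least half the smallest dimension of a non-zero coadjoint orbit.
\end{theorem}

In characteristic $p$, Timmins \cite{Tim} excluded dimension one for open subgroups of $SL_2(F)$, where $F\neq\Qp$ is a finite extension of $\Qp$.

In the other direction, Dospinescu, Pa\v{s}k\=unas and Schraen \cite{DPS2} proved that an admissible Banach representation with an infinitesimal character has dimension less than twice that of the flag variety. They asked whether the dimension of the flag variety is itself a bound \cite[Remark 6.2]{DPS2}. For $GL_2$, Sorgdrager \cite{Sor} proved this, and Zhao \cite{Zhao} obtained equality:

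\begin{theorem}\label{SZ}
Let $p>2$. An infinite dimensional admissible Banach representation of $GL_2(F)$, or of the units of the quaternion algebra over $F$, with an infinitesimal character has dimension $[F:\Qp]$.
\end{theorem}

The same value was found earlier in \cite{BHHMS} for generic mod $p$ Hecke eigenspaces of $GL_2(F)$ with $F$ unramified.

\subsection{Aims}

We will prove an exact formula for all reductive groups, in both characteristics. It is best stated for families. Let $R$ be a complete Noetherian local $\Zp$-algebra with maximal ideal $\mathfrak n$ and finite residue field. Write $R^{\rm rig}$ for the ring of functions on its rigid generic fibre, $D(G)$ for the locally analytic distribution algebra over $\Qp$, and $Z(\g)$ for the centre of $U(\g)\subseteq D(G)$.

\begin{definition}
For a finitely generated $R[[G]]$-module $M$, put $M^{\rm an}:=(R^{\rm rig}\widehat\otimes D(G))\otimes_{R[[G]]}M$. We call $M$ \emph{$Z(\g)$-finite} if every element of $Z(\g)$, acting on $M^{\rm an}$, satisfies a monic polynomial with coefficients in $R^{\rm rig}$.
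\end{definition}

In section 3 we attach to every finitely generated $kG$-module $N$ its \emph{associated variety} $\VV(N)\subseteq\g^*$. This is a closed cone, defined over $\Qp$ and stable under the coadjoint action, and it is additive on exact sequences.

\textbf{\underline{Notation:}} Orbits are always geometric, i.e.\ taken over $\overline{\mathbb Q}_p$. For reductive $\g$, the nilpotent cone is $\NN\subseteq\g^*$.

\begin{theorem}\label{A}
Let $\g$ be reductive, and let $M$ be a finitely generated, $p$-torsion-free, $Z(\g)$-finite $R[[G]]$-module. Then for every non-zero subquotient $N$ of $M/\mathfrak nM$ there is a Galois-stable nilpotent orbit $O\subseteq\VV(N)$ such that
\[ \Dim N=\tfrac12\dim\VV(N)=\tfrac12\dim O. \]
\end{theorem}

The dimension of an admissible Banach representation $\Pi$ is that of its reduction modulo a uniformiser. If $M$ is a lattice in the dual of $\Pi$, then $M^{\rm an}$ is dual to $\Pi^{\rm la}$ by \cite[Theorem 7.1]{ST}. Taking $R$ to be the ring of integers of the coefficient field gives:

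\begin{corollary}\label{Banach}
Let $\g$ be reductive, and let $\Pi\neq0$ be an admissible Banach representation of $G$ such that $\Pi^{\rm la}$ is killed by an ideal of finite codimension in $Z(\g)$. Then $\Dim\Pi$ is half the dimension of a Galois-stable nilpotent orbit. For $GL_n(F)$, the dimensions which occur are precisely the numbers
\begin{equation}\label{list}
[F:\Qp]\sum_{i<j}n_in_j,\qquad n=n_1+\dots+n_s.
\end{equation}
\end{corollary}

Indeed, a Galois-stable orbit for $GL_n(F)$ has the same Jordan type at each embedding of $F$, so half its dimension has the form (\ref{list}). Each such number is attained by the continuous functions on a partial flag variety. For $GL_6(\Qp)$, for instance, the possible dimensions are $0,5,8,9,11,12,13,14,15$. The corollary contains Theorem \ref{SZ}, now also for $p=2$, and it answers the question of \cite{DPS2}.

For arithmetic families we use \cite[Theorem 1.1 and \S1.3]{DPS1}. Let $G$ be open in the $\Qp$-points of a connected reductive group split over $E$, let $R$ be an $\OO_E$-algebra with the same residue field, and let $\chi:Z(\g)\to R^{\rm rig}$ be a homomorphism. Assume that:
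\begin{itemize}
\item the quotient of $M$ by some $M$-regular sequence in $\mathfrak n$ is finitely generated and projective over $\OO_E[[G]]$;
\item for each irreducible algebraic representation $V$, the ring $R$ acts on $V\otimes_{\OO_E[[G]]}M$ through a reduced quotient, at whose characteristic zero closed points $\chi$ is the infinitesimal character of $V$.
\end{itemize}
It is shown there that $M$ is then $p$-torsion-free, and that $Z(\g)$ acts on the dual of $M^{\rm an}$ through $\chi$. These assumptions are verified in \cite{DPS1} for suitable localisations of the completed homology of definite unitary groups, and for the patched modules of \cite{CEGGPS}. In those cases $M/\mathfrak nM$ is dual to a mod $p$ Hecke eigenspace.

\begin{corollary}
Under these assumptions, the dimension of every non-zero subquotient of the smooth representation dual to $M/\mathfrak nM$ is half the dimension of a Galois-stable nilpotent orbit. For $GL_n(F)$ it belongs to the list (\ref{list}).
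\end{corollary}

Theorem \ref{A} rests on three statements. The first two concern arbitrary modules in characteristic $p$.

\begin{theorem}\label{lower}
For any $G$ and any finitely generated $kG$-module $M$, every coadjoint orbit in $\VV(M)$ has dimension at most $2\Dim M$.
\end{theorem}

\begin{theorem}\label{upper}
Let $\g$ be reductive, and let $M\neq0$ be a finitely generated $kG$-module with $\VV(M)\subseteq\NN$. Then $\VV(M)$ contains a Galois-stable orbit of dimension at least $2\Dim M$.
\end{theorem}

\begin{theorem}\label{symbol}
Let $M$ be a finitely generated, $p$-torsion-free $R[[G]]$-module. Suppose that $u\in U(\g)$ acts on $M^{\rm an}$ as an $R^{\rm rig}$-linear combination of elements of $U(\g)$ of smaller degree. Then the principal symbol of $u$ vanishes on $\VV(M/\mathfrak nM)$.
\end{theorem}

\emph{Proof of Theorem \ref{A}.} If $z\in Z(\g)$ has positive degree, then Theorem \ref{symbol} applies to a power of $z$. The symbols of these $z$ cut out $\NN$, so $\VV(N)\subseteq\VV(M/\mathfrak nM)\subseteq\NN$. Hence $\VV(N)$ is a finite union of orbits, and $\dim\VV(N)\leq2\Dim N$ by Theorem \ref{lower}. Theorem \ref{upper} supplies a Galois-stable orbit $O\subseteq\VV(N)$ with $\dim O\geq 2\Dim N$.\qed

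\textbf{\underline{Note:}} Theorem \ref{symbol} also places $\VV(M/\mathfrak nM)$ inside the variety of the annihilator of $M^{\rm an}$ in $U(\g)$. We do not prove that the two coincide, and we do not determine which orbits occur for a general group.

\subsection{Outline}

The subgroups $G^{p^n}$ become commutative very quickly as $n$ grows. In section 3 we use this to make the group ring of the additive group $\g$ act asymptotically on $M$, and we measure the action by a growth rate, adapting \cite[\S3.3]{Jones} from prime rings to modules. The points of the resulting spectrum are sections of $\g^*\otimes\OO(1)$ on the Fargues--Fontaine curve, and $\VV(M)$ is their Zariski closure.

Section 4 proves Theorem \ref{symbol}. The idea of carrying symbols from distribution algebras of large radius to the reduction mod $p$ comes from \cite{Sor}. We carry the whole Witt vector expansion, and we do so in families.

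Section 5 proves Theorem \ref{upper}. It is an analogue of Laumon's bound for the global nilpotent cone \cite{Laumon}.

Section 6 proves Theorem \ref{lower} by Bernstein's counting argument \cite{Bern}. The linear independence which this requires comes from an approximate control theorem. As in \cite{Ard} and \cite[\S3.4]{Jones}, we conjugate by $p^n$-th powers and multiply by an adjugate matrix. A zero estimate bounds the loss in doing so, and a localisation of the module makes the determinant regular.

\section{Preliminaries}

\subsection{Uniform groups}

Dimension is unchanged by restriction to an open subgroup, and Proposition \ref{variety} will show the same for $\VV$. So we assume that $G=\exp(L)$ is uniform, with $[L,L]\subseteq p^2L$; see \cite[Chapters 7 and 9]{DDMS}. Fix a basis $e_1,\dots,e_d$ of $L$, and put $b_i:=\exp(e_i)-1$ and $G_n:=\exp(p^nL)$.

Let $\m$ be the maximal ideal of $kG$, and let $\deg$ be the $\m$-adic valuation. Then $\gr kG=k[X_1,\dots,X_d]$ with $X_i=\gr b_i$. For a finitely generated module $M$, put $F^tM:=\m^{\lceil t\rceil}M$ for real $t>0$, and $F^tM:=M$ for $t\leq0$. By definition, $\Dim M$ is the Krull dimension of $\gr M$, so $\dim_kM/F^tM=O(t^{\Dim M})$. The \emph{operator degree} of $\lambda\in kG$ is
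\[ \op(\lambda):=\sup\{s:\lambda F^tM\subseteq F^{t+s}M\text{ for all }t\}\geq\deg\lambda. \]

\begin{lemma}\label{comm}
Let $i,j\geq0$.

i. If $\gamma\in p^iL$ and $\gamma'\in p^jL$, then $\exp(\gamma+\gamma')\equiv\exp(\gamma)\exp(\gamma')$ modulo $G_{i+j}$. Also $\deg(g-1)\geq p^j$ for $g\in G_j$.

ii. $F^tM$ is spanned by elements $\mu y$ with $y\in M$, $\mu\in kG_j$ and $\deg\mu\geq t-dp^j$.

iii. If $\lambda\in kG_i$ and $\mu\in kG_j$, then $\deg[\lambda,\mu]\geq\max\{p^{i+j},\ \deg\mu+p^{i+j}-p^j\}$.
\end{lemma}

\begin{proof}
Part $i$ follows from the Campbell--Hausdorff formula and the identity $g^{p^j}-1=(g-1)^{p^j}$. The ring $kG_j$ consists of the series in the $b_l^{p^j}$, and $k[X]$ is free over $k[X_1^{p^j},\dots,X_d^{p^j}]$ on monomials of degree at most $dp^j$. This gives $ii$. For $iii$ we may take $\lambda\in G_i$. Conjugation by $\lambda$ changes each $b_l^{p^j}$ by an element of degree at least $p^{i+j}$, and we apply this to each monomial of $\mu$.
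\end{proof}

\subsection{Asymptotic representations}

Let $\Zp[\g]$ be the ordinary group ring of the additive group $\g$, with basis $\langle\gamma\rangle$ for $\gamma\in\g$. Its reduction $\Fp[\g]$ is a perfect ring, so its $p$-adic completion is the ring of Witt vectors $W(\Fp[\g])$. Put $T_i:=\langle e_i\rangle-1$, and define
\[ \theta_n\Big(\sum c_\gamma\langle\gamma\rangle\Big):=\sum c_\gamma\exp(p^n\gamma). \]
For any given element this makes sense once $n$ is large. We use it with coefficients in $\Fp$, $\Zp$ or $\Qp$.

\begin{lemma}\label{theta}
Let $a,a'\in\Fp[\g]$ be supported on $p^{-m}L$, and let $n>m$.

i. $\theta_n(a)\in kG_{n-m}$, $\ \theta_n(a^p)=\theta_{n+1}(a)$, and $\deg(\theta_n(aa')-\theta_n(a)\theta_n(a'))\geq p^{2n-2m}$.

ii. $\deg(\theta_n(a)^{p^j}-\theta_{n+j}(a))\geq p^{2n-2m+j-1}$ for all $j\geq0$.
\end{lemma}

\begin{proof}
Part $i$ is immediate from Lemma \ref{comm}($i$). For $ii$ we use induction on $j$. Write $\theta_n(a)^{p^j}=\lambda+\epsilon$, where $\lambda=\theta_{n+j}(a)$ and $\epsilon\in kG_{n-m}$ has degree at least $t:=p^{2n-2m+j-1}$. By $i$, $\lambda^p-\theta_{n+j+1}(a)$ has degree at least $pt$.

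By Jacobson's formula, $(\lambda+\epsilon)^p-\lambda^p-\epsilon^p$ is a linear combination of elements obtained from $\epsilon$ by $p-1$ applications of $\ad\lambda$ and $\ad\epsilon$. Both maps raise degrees in $kG_{n-m}$ by at least $t$; for $\ad\lambda$ this is Lemma \ref{comm}($iii$). So $(\lambda+\epsilon)^p-\lambda^p$ has degree at least $pt$.
\end{proof}

\subsection{The Fargues--Fontaine curve}

Let $C$ be an algebraically closed field of characteristic $p$, complete for a non-trivial real valuation $v$. Let $B$ be the completion of $W(\OO_C)[1/p,1/[\varpi]]$, where $0\neq\varpi\in\m_C$, for the Gauss valuations
\[ \nu_s\Big(\sum p^i[c_i]\Big):=\min_i\,(i+sv(c_i)),\qquad s>0. \]
Put $\nu:=\nu_1$, $P_n:=B^{\varphi=p^n}$ and $X:=\operatorname{Proj}\bigoplus_{n\geq0}P_n$. We use the following results from \cite[Chapters 1, 4, 6 and 8]{FF} and \cite[\S II.2]{FS}.

\begin{itemize}
\item[(F1)] $\nu$ is multiplicative on $B$, and finite on non-zero elements. Each $P_n$ is a $\Qp$-Banach space for the norm $p^{-\nu}$, and $P_0=\Qp$. The map $z\mapsto\log[z]$ is an isomorphism of topological groups $1+\m_C\to P_1$. For $n\geq1$, each element of $P_n$ is a product of $n$ elements of $P_1$.
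\item[(F2)] $X$ is a connected Dedekind scheme with $H^0(\OO(n))=P_n$. There is an isomorphism $\deg:\operatorname{Pic}X\to\mathbb Z$ under which $\OO(1)$ and all closed points have degree $1$. The global sections of a coherent sheaf form a $\Qp$-Banach space, and morphisms induce continuous maps. An extension $C\subseteq C'$ induces a morphism $X_{C'}\to X_C$ compatible with $\OO(1)$.
\item[(F3)] Every vector bundle is a direct sum of the stable bundles $\OO(\lambda)$ of slope $\lambda\in\mathbb Q$. Slopes add under tensor products, and $H^1(\OO(\lambda))=0$ for $\lambda\geq0$.
\item[(F4)] $H^0(\OO(1/h))$ is the group of points $\m_C$ of a one-dimensional formal group on which $p$ acts by $y\mapsto y^{p^h}$. This identification, like that of $P_1$, is functorial in perfectoid $C$-algebras. So a morphism $\OO(1/h)\to\OO(1)$ induces a map $\m_C\to1+\m_C$ which, on each disc $v(y)\geq v(\varpi)$, is given by an element of $\OO_C\langle(y/\varpi)^{1/p^\infty}\rangle$.
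\end{itemize}

Let $\mathbb K$ be the function field of $X$. Since $X$ is normal and $H^0(\OO)=\Qp$, the field $\Qp$ is algebraically closed in $\mathbb K$.

\section{The Associated Variety}

In this section, $M$ is a non-zero finitely generated $kG$-module.

\subsection{Growth rates}

\begin{definition}
The \emph{growth rate} of $a\in\Fp[\g]$ on $M$ is $\rho(a)=\rho_M(a):=\liminf_n p^{-n}\op(\theta_na)\in[0,\infty]$.
\end{definition}

Two good filtrations on $M$ differ by a bounded shift, so any of them may be used to compute $\rho$.

\begin{lemma}\label{growth}
i. $\rho(1)=0$, $\ \rho(a+a')\geq\min\{\rho(a),\rho(a')\}$, $\ \rho(aa')\geq\rho(a)+\rho(a')$ and $\rho(a^p)=p\rho(a)$.

ii. $\rho$ is invariant under the adjoint action of $G$, and $\rho(\langle\gamma\rangle-1)\geq p^j$ for $\gamma\in p^jL$, $j\in\mathbb Z$.

iii. If $0\neq N\subsetneq M$ is a submodule, then $\rho_M=\min\{\rho_N,\rho_{M/N}\}$.

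iv. If $\rho'$ is defined using a lattice $L'\subseteq L$ of the same kind, then $c\rho\leq\rho'\leq c^{-1}\rho$ for some $c>0$.
\end{lemma}

\begin{proof}
Parts $i$ and $ii$ follow from Lemmas \ref{comm} and \ref{theta}, and from the identity $\theta_n(\operatorname{Ad}(g)a)=g\theta_n(a)g^{-1}$.

$iii$. Give $N$ and $M/N$ the induced filtrations, which are good. The inequality $\leq$ is then clear. If $\lambda$ has operator degree at least $s$ on both, then induction gives $\lambda^jF^tM\subseteq F^{t+js}M+(N\cap F^{t+(j-1)s}M)$. Hence $\rho_M(a^j)\geq(j-1)\min\{\rho_N(a),\rho_{M/N}(a)\}$. Let $j$ run through the powers of $p$.

$iv$. Put $\rho^\flat(a):=\liminf_n p^{-n}\sup\{s:\theta_n(a)M\subseteq F^sM\}$. Clearly $\rho\leq\rho^\flat$. Commuting $\theta_n(a)$ past the elements $\mu\in kG_n$ of Lemma \ref{comm}($ii$), by means of Lemma \ref{comm}($iii$), gives $\rho\geq\rho^\flat-d$.

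Since $L'\supseteq p^jL$ for some $j$, Lemma \ref{comm}($ii$) also shows that the two filtrations on $M$ are equivalent up to a linear change of index. So the two functions $\rho^\flat$ agree up to a bounded factor. This gives the inequalities up to an additive constant, which we remove by replacing $a$ with $a^{p^j}$ for large $j$.
\end{proof}

\subsection{The spectrum}

Let $\Sigma$ be the Berkovich spectrum of the seminorm $p^{-\rho}$. Its points $x$ are the multiplicative valuations $v_x:\Fp[\g]\to[0,\infty]$ with $v_x\geq\rho$. By \cite[Theorems 1.2.1 and 1.3.1]{Berk} and Lemma \ref{growth}($i$), $\Sigma$ is compact and non-empty, and
\begin{equation}\label{min}
\rho(a)=\min_{x\in\Sigma}v_x(a)\quad\text{for all }a\in\Fp[\g].
\end{equation}
By compactness and Zorn's lemma, there is a minimal closed subset $\Sigma_0\subseteq\Sigma$ on which all these minima are attained. We fix one.

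Each point is induced by a ring homomorphism $x:\Fp[\g]\to\OO_C$, for a suitable field $C$. By Lemma \ref{growth}($ii$), $\gamma\mapsto x\langle\gamma\rangle$ is a continuous character $\g\to1+\m_C$. So we obtain a $\Qp$-linear map
\[ \xi_x:\g\to P_1,\qquad\gamma\mapsto\log[x\langle\gamma\rangle], \]
that is, a section of $\g^*\otimes\OO(1)$. A homogeneous $f\in S(\g)$ of degree $e$ has a value $f(\xi_x)\in P_e$.

\begin{definition}
Let $I(M)\subseteq S(\g)$ be the ideal spanned by the homogeneous $f$ such that $f(\xi_x)=0$ for all $x\in\Sigma$. The \emph{associated variety} $\VV(M)\subseteq\g^*$ is its zero set. We put $\VV(0):=\emptyset$.
\end{definition}

For $a=\sum p^i[a_i]\in W(\Fp[\g])[1/p]$, define $\nu_M(a):=\min_i(i+\rho(a_i))$. Let $l_J=(l_{1,J},\dots,l_{d,J})$, where
\[ l_{i,J}:=\sum_{j=1}^J(-1)^{j-1}T_i^j/j\in\Qp[\g]. \]

\begin{lemma}\label{criterion}
For homogeneous $f\in S(\g)$, the following are equivalent: (a) $f\in I(M)$; (b) $f(\xi_x)=0$ for all $x\in\Sigma_0$; (c) $\nu_M(f(l_J))\to\infty$ as $J\to\infty$.
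\end{lemma}

\begin{proof}
A point $x$ induces a map $[x]:W(\Fp[\g])[1/p]\to B$. By (\ref{min}), $\nu_M(a)$ is the infimum of $\nu([x]a)$ over $\Sigma$, and also over $\Sigma_0$. Since $v_x(T_i)\geq1$, the $j$-th Teichm\"uller coefficient of $[x]T_i$ has valuation at least $p^{-j}$, and so $\nu([x]T_i)\geq1$. Therefore $\nu(f(\xi_x)-[x]f(l_J))\to\infty$ uniformly in $x$, and the equivalences follow.
\end{proof}

\begin{proposition}\label{variety}
$\VV(M)$ is a closed cone, defined over $\Qp$, stable under the coadjoint action, and independent of $L$. If $N\subseteq M$ is a submodule, then $\VV(M)=\VV(N)\cup\VV(M/N)$.
\end{proposition}

\begin{proof}
By Lemma \ref{growth}($ii$), $I(M)$ is stable under $G$, and hence under $\ad\g$. By Lemma \ref{growth}($iv$), a point of the spectrum for one lattice becomes a point for another after rescaling its valuation, which does not alter $\xi_x$. Additivity follows from Lemma \ref{growth}($iii$) and Lemma \ref{criterion}(c).
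\end{proof}

\section{Infinitesimal Characters}

Let $M$ be as in Theorem \ref{symbol}, and assume that $M\neq0$. Choose generators $Y_1,\dots,Y_h$ of $\mathfrak n$. Then $R$ is finite over $\Zp[[Y]]$, so $M$ is finitely generated over $\Lambda:=\Zp[[Y]][[G]]$. Bars will denote reduction mod $p$.

\subsection{Saturated filtrations}

For $\delta>0$ and $0<\varepsilon\leq1$, define
\[ w\Big(\sum c_{\beta\alpha}Y^\beta b^\alpha\Big):=\min\,(v_p(c_{\beta\alpha})+\delta|\beta|+\varepsilon|\alpha|). \]
This is a ring filtration on $\Lambda$ by \cite[Proposition 4.2]{ST}. Let $M^t$ be the submodule spanned by the elements $\lambda y$ with $w(\lambda)\geq t$ and $y\in M$. The next lemma is a version for families of a result in \cite[\S5]{Sor}.

\begin{lemma}\label{saturated}
There is $\delta_0\in(0,1]$ such that, whenever $\delta\leq\delta_0$ and $\varepsilon\leq\delta_0\delta$, we have $pM\cap M^{t+1}=pM^t$ for all $t$.
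\end{lemma}

\begin{proof}
Write $M=\Lambda^m/H$, and identify $\overline\Lambda^m$ additively with $\Fp[[Y,X]]^m$. The \emph{leading form} of a non-zero element is its component of lexicographically least bidegree $(|\beta|,|\alpha|)$. The leading forms of elements of $\overline H$ span a submodule $H^*\subseteq\Fp[Y,X]^m$. Fix a bigraded vector space complement $H^\dagger$ to $H^*$.

Choose finitely many $h_i\in H$ such that the leading forms of the $\overline h_i$ generate $H^*$, and let $(s_i,t_i)$ be their bidegrees. Take $\delta_0$ with $\delta_0(s_i+1)\leq1$ and $\delta_0t_i<1$ for all $i$. For $\delta,\varepsilon$ as stated, $w(h_i)=\delta s_i+\varepsilon t_i$, and the leading form of $\overline h_i$ is its part of least weight.

Let $\overline y\in\overline H$ have weight at least $t$. Successive approximation gives $\overline y=\sum\overline\lambda_i\overline h_i+r$, where $w(\lambda_i)+w(h_i)\geq t$ and all components of $r$ lie in $H^\dagger$. Since $r\in\overline H$, it cannot have a leading form, so $r=0$. Thus $\overline y$ lifts to an element of $H$ of weight at least $t$.

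Now suppose that $y\in\Lambda^m$ and $py=y_1+y_2$, with $y_1\in H$ and $w(y_2)\geq t+1$. Choose $y_0\in H$ with $\overline y_0=\overline y_1$ and $w(y_0)\geq t+1$. As $M$ is $p$-torsion-free, $y_1-y_0=py'$ with $y'\in H$. Then $p(y-y')=y_0+y_2$, so $w(y-y')\geq t$.
\end{proof}

Fix $\delta:=\delta_0/2$, and let $w_n$ be the weight with $\varepsilon=p^{-n}$. For large $n$, the lemma applies to both $(\delta,\varepsilon)$ and $(2\delta,2\varepsilon)$. So the filtration defines a $\Qp$-norm on $M[1/p]$. The completion $\widehat M_n$ is a module over the $w_n$-completion of $\Lambda[1/p]$, which contains $D(G)$ and the functions on the open unit polydisc in $Y$.

Let $\omega_n(\lambda)$ be the operator degree of $\lambda$ on $\widehat M_n$, and let $\overline\omega_n$ be the operator degree on $\overline M$ for the quotient filtration. We claim that
\begin{equation}\label{sandwich}
\min\{\overline\omega_n(\overline\lambda),\tfrac12\}\leq\omega_n(\lambda)\leq\overline\omega_n(\overline\lambda)\quad\text{for all }\lambda\in\Lambda.
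\end{equation}
The second inequality is clear. For the first, let $s$ be the left hand side. Let $M_0^t$ be the image of the set of vectors in $\Lambda^m$ all of whose monomials $Y^\beta b^\alpha$ have weight at least $t$, so that $M^t=\sum_{i\geq0}p^iM_0^{t-i}$. For $y\in M_0^t$ we can write $\lambda y=y'+py''$ with $y'\in M_0^{t+s}$. Then $py''$ has degree at least $2t$ for the parameters $(2\delta,2\varepsilon)$, so $y''$ has degree at least $2t-1$ for them. Hence $y''\in M^{t-1/2}$ and $\lambda y\in M^{t+s}$, which proves the claim.

\subsection{Passing to the limit}

If $g\in G_j$, then the binomial theorem gives $w_n(g-1)\geq\min_{0\leq i\leq j}(j-i+p^{i-n})$. Taking $j=n$, and then $j=2n-2m$ with $m$ fixed, we obtain
\begin{equation}\label{estimates}
w_n(\theta_nT_i)\geq1,\qquad w_n(\theta_n(aa')-\theta_n(a)\theta_n(a'))\to\infty\quad\text{for }a,a'\in\Qp[\g].
\end{equation}
So $\omega(a):=\liminf\omega_n(\theta_na)$ and $\overline\omega(a):=\liminf\overline\omega_n(\theta_na)$ are ring filtrations on $\Qp[\g]$ and $\Fp[\g]$ respectively. They satisfy (\ref{sandwich}), and $\omega(pa)=\omega(a)+1$. As $\omega\geq0$ on $\Zp[\g]$, it extends by continuity to $W(\Fp[\g])[1/p]$, with the same properties.

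\begin{proposition}\label{witt}
Let $N:=M/\mathfrak nM$. Then $\omega(a)\leq\nu_N(a)$ for all $a\in\Qp[\g]$.
\end{proposition}

\begin{proof}
Operator degrees can only increase on passing to a quotient, so $\overline\omega\leq\rho_N$.

Next we show that $\overline\omega(a^p)=p\overline\omega(a)$. Every $\lambda\in\Fp G$ commutes with $Y$, so its operator degree on $\overline M$ does not decrease if $\delta$ is increased while $\varepsilon$ is fixed. Comparing $(\delta,p^{-n})$ with $(p\delta,p^{-n})=p(\delta,p^{-n-1})$ gives $\overline\omega_n(\lambda)\leq p\overline\omega_{n+1}(\lambda)$. Since $\theta_n(a^p)=\theta_{n+1}(a)$, we get $\overline\omega(a^p)\leq p\overline\omega(a)$. The reverse inequality holds in any filtered ring.

For $c\in\Fp[\g]$ and all $j$, we deduce from (\ref{sandwich}) that
\[ \overline\omega(c)\geq\omega([c])\geq p^j\omega([c^{1/p^j}])\geq\min\{\overline\omega(c),p^j/2\}. \]
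So $\omega([c])=\overline\omega(c)$.

Now let $a=\sum p^i[a_i]$ and $t:=\min_i(i+\overline\omega(a_i))\leq\nu_N(a)$. We may assume that $t$ is finite, and we let $i_0$ be the least index attaining it. The terms with $i<i_0$ have $\omega>t$. The sum of the others is $p^{i_0}a'$ with $\overline{a'}=a_{i_0}$, so it has $\omega\leq t$ by (\ref{sandwich}). Therefore $\omega(a)\leq t$.
\end{proof}

\emph{Proof of Theorem \ref{symbol}.} Let $u$ have degree $e$ and symbol $f$, written as a combination of ordered monomials in the $e_i$.

An element of $R^{\rm rig}$ is a finite sum of products of elements of $R$ with functions on the open polydisc. So it acts on $\widehat M_n$ with operator degree bounded below independently of $n$. The image of $M^{\rm an}$ in $\widehat M_n$ is dense, so the relation satisfied by $u$ holds on $\widehat M_n$.

By (\ref{estimates}), $p^ne_i=\log(1+\theta_nT_i)$ has $w_n\geq0$. Multiplying the relation by $p^{ne}$, we find that
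\[ \omega_n(f(p^ne_1,\dots,p^ne_d))\geq n-\text{constant}. \]
Also $w_n(p^ne_i-\theta_nl_{i,J})\geq\kappa_J:=\min_{j>J}(j-v_p(j))$. So (\ref{estimates}) gives $\omega(f(l_J))\geq\kappa_J-\text{constant}$, which tends to infinity with $J$. By Proposition \ref{witt} and Lemma \ref{criterion}, $f\in I(N)$.\qed

\section{Nilpotent Sections}

In this section $\g$ is reductive, and we identify it with $\g^*$ using a non-degenerate invariant symmetric form $(\cdot,\cdot)$. Fix a non-zero section $\xi$ of $\g^*\otimes\OO(1)$ on $X=X_C$ which is generically nilpotent, and write $\xi(e_i)=\log[1+t_i]$. We will bound the number of independent parameters among the $t_i$.

\subsection{The tangent sheaf}

After trivialising $\OO(1)$ generically, $\xi$ is a point of $\NN(\mathbb K)$. Its Zariski closure over $\Qp$ is geometrically irreducible, because $\Qp$ is algebraically closed in $\mathbb K$. So $\xi$ lies in a Galois-stable orbit $O$, of dimension $2r$ say.

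For $y\in O$, an $\mathfrak{sl}_2$-triple gives a grading on $\g$. The subspaces $\mathfrak p:=\g_{\geq0}$ and $\mathfrak u:=\g_{\geq2}$ depend only on $y$, and
\[ [\mathfrak p,y]=\mathfrak u,\qquad\ker\ad y\subseteq\mathfrak p,\qquad(\mathfrak p,\mathfrak u)=0; \]
see \cite[Chapters 3 and 4]{CM}. These parabolics form one conjugacy class $\mathcal P$, which is a projective variety over $\Qp$, and $\mathfrak u=\mathfrak u(\mathfrak p)$ is determined by $\mathfrak p$. Let $q:=\dim\mathfrak p$, and put
\[ \mathcal Y:=\{(y,w)\in\g\times\textstyle\bigwedge^q\g:\ w\text{ spans }\bigwedge^q\mathfrak p\text{ and }y\in\mathfrak u(\mathfrak p),\text{ for some }\mathfrak p\in\mathcal P\}. \]
This is a smooth variety, cut out of $\{w\neq0\}$ by bihomogeneous polynomials over $\Qp$. Its tangent bundle is spanned by the vectors $([a,y],aw)$ for $a\in\g$, the vectors $(u,0)$ for $u\in\mathfrak u$, and $(0,w)$.

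The parabolic of $\xi$ is a point of $\mathcal P(\mathbb K)$, so it extends to a morphism $X\to\mathcal P$. This is given by a nowhere vanishing section $w\in\bigwedge^q\g\otimes P_e$ for some $e\geq0$, and it determines a subbundle $\mathfrak u\subseteq\g\otimes\OO$. The pair $\zeta:=(\xi,w)$ satisfies the equations of $\mathcal Y$. Define
\[ \EE:=[\g\otimes\OO,\xi]+\mathfrak u(1)\ \subseteq\ \g\otimes\OO(1), \]
a vector bundle of rank $2r$.

\begin{lemma}\label{degree}
Every subsheaf $\FF\subseteq\EE$ has degree at most $r$.
\end{lemma}

\begin{proof}
The Kirillov form $\Omega([a,\xi],[a',\xi]):=(\xi,[a,a'])$ is a symplectic form on the generic fibre of $\EE$, with values in rational sections of $\OO(1)$. A local section $u$ of $\mathfrak u(1)$ is generically of the form $[a',\xi]$ with $a'\in\mathfrak p$. Hence $\Omega([a,\xi],u)=(a,u)$, and $\Omega$ vanishes on $\mathfrak u(1)\times\mathfrak u(1)$. So $\Omega$ is a regular map $\bigwedge^2\EE\to\OO(1)$. This is the familiar extension of $\Omega$ to the Jacobson--Morozov resolution \cite{Pan}.

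Let $\FF$ have rank $s$, and let $\FF_0$ be the radical of $\Omega$ on $\FF$, of rank $s_0\leq2r-s$. As $\FF_0\subseteq\OO(1)^d$, we have $\deg\FF_0\leq s_0$. The determinant of $\Omega$ is a non-zero map $\det(\FF/\FF_0)^{\otimes2}\to\OO(s-s_0)$. Therefore $\deg\FF\leq s_0+\frac12(s-s_0)\leq r$.
\end{proof}

Call $(\dot\xi,\dot w)\in(\g\otimes P_1)\oplus(\bigwedge^q\g\otimes P_e)$ a \emph{tangent vector} if it satisfies the linearisations at $\zeta$ of the equations of $\mathcal Y$.

\begin{lemma}\label{tangent}
There is a set $S\subseteq\{1,\dots,d\}$ with $|S|\leq r$ such that the tangent vectors with $\dot\xi(e_i)=0$ for all $i\in S$ form a finite dimensional $\Qp$-vector space.
\end{lemma}

\begin{proof}
Locally on $X$, a tangent vector is a section of the pullback of the tangent bundle of $\mathcal Y$. So $\dot\xi\in H^0(\EE)$. If $\dot\xi=0$, then $\dot w$ is generically a multiple of $w$, because $[a,\xi]\in\mathfrak u$ forces $a\in\mathfrak p$. As $w$ vanishes nowhere, it follows that $\dot w\in\Qp w$. So it suffices to make $H^0(\EE_S)$ finite dimensional, where $\EE_S$ is the kernel of the coordinate projection $\EE\to\OO(1)^S$.

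Let $\mu(S)\geq0$ be the largest degree of a subsheaf of $\EE_S$. Then $\mu(\emptyset)\leq r$ by Lemma \ref{degree}. Subsheaves of degree $\mu(S)$ are saturated in $\EE_S$. They are also closed under intersection, since $\deg(\FF\cap\FF')+\deg(\FF+\FF')=\deg\FF+\deg\FF'$. So there is a smallest one. If $\mu(S)>0$, then some coordinate $i$ is non-zero on it, and $\mu(S\cup\{i\})<\mu(S)$. After at most $r$ steps we reach $\mu(S)=0$.

A maximal generically independent family of global sections now gives a subsheaf $\OO^s\subseteq\EE_S$. It has degree $\mu(S)$, so it is saturated, and it therefore contains every global section. Hence $H^0(\EE_S)=\Qp^s$.
\end{proof}

\subsection{Deforming a section}

Let $C_\emptyset\subseteq C$ be a complete, algebraically closed, non-trivially valued subfield. For $S\subseteq\{1,\dots,d\}$, let $C_S$ be the completed algebraic closure of $C_\emptyset(t_i:i\in S)$ in $C$.

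\begin{proposition}\label{parameters}
There is a set $S$ with $|S|\leq r$ such that $t_1,\dots,t_d\in C_S$.
\end{proposition}

\begin{proof}
We may assume that $C=C_{\{1,\dots,d\}}$. Fix a non-principal ultrafilter on $\mathbb N$. Let $C'$ be the field of bounded sequences in $C$, modulo those tending to zero along the ultrafilter. It is a complete, algebraically closed extension of $C$, and we write $P_n'$ for its spaces of sections.

The map $W(\OO_C)^{\mathbb N}=W(\OO_C^{\mathbb N})\to W(\OO_{C'})$ takes a sequence to an element whose Gauss valuations are the ultralimits of those of its terms. So it extends, with the same property, to uniform limits of sequences from $W(\OO_C)^{\mathbb N}[1/p]$. By (F1), these include all bounded sequences in $P_1$, and hence all bounded sequences in $P_n$. Thus bounded sequences in $P_n$ have \emph{limits} in $P_n'$, compatibly with sums, products and norms.

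Choose $S$ by applying Lemma \ref{tangent} to the pullback of $\zeta$ to $X_{C'}$, and suppose that $C_S\neq C$. Choose $S'\supseteq S$ maximal such that $C_{S'}\neq C$, and choose $j\notin S'$. Then $C$ is the completed algebraic closure of $C_{S'}(t_j)$, and $t_j\notin C_{S'}$. Let $\mathcal Z$ be the orbit of $\zeta$ under the isometric automorphisms of $C$ over $C_{S'}$. These automorphisms act isometrically on each $P_n$.

\emph{Step 1: no neighbourhood of $\zeta$ in $\mathcal Z$ is totally bounded.} If $\eta\in C_{S'}$ is smaller than the distance from $t_j$ to $C_{S'}$, then $t_j\mapsto t_j+\eta$ defines an isometric automorphism of the completion of $C_{S'}(t_j)$. It tends pointwise to the identity as $\eta\to0$.

The separable closure of this completion is dense in $C$. So, by continuity of roots, we can choose extensions $\sigma_\eta$ to $C$ which move a given finite set by less than a given amount, for all sufficiently small $\eta$. By (F1), we can therefore put $\sigma_\eta\zeta$ in any given neighbourhood of $\zeta$ for all small $\eta$.

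Fix a small $\eta\neq0$, and consider the points $\sigma_{c\eta}\zeta$ for $c\in\overline{\mathbb F}_p$. The $j$-th coordinates of two of them differ by $\log[z]$, where $v(z-1)=v(\eta)$. So by (F1) their mutual distances are bounded away from zero.

\emph{Step 2: constructing tangent vectors.} Since $\mathcal Z$ is homogeneous, the number of balls of radius $p^{-n-1}$ in one of its balls of radius $p^{-n}$ depends only on $n$. By Step 1, this number is infinite for all $n$ in some sequence $n_1<n_2<\cdots$. So there are points $\zeta_{m,i}\in\mathcal Z$, for $m,i\geq1$, with
\[ \|\zeta_{m,i}-\zeta\|\leq p^{-n_m},\qquad\|\zeta_{m,i}-\zeta_{m,i'}\|>p^{-n_m-1}\quad\text{for }i\neq i'. \]
Let $\dot\zeta_i$ be the limit over $m$ of $p^{-n_m}(\zeta_{m,i}-\zeta)$. Each $\zeta_{m,i}$ satisfies the equations of $\mathcal Y$. Expanding these about $\zeta$ and dividing by $p^{n_m}$ shows that $\dot\zeta_i$ is a tangent vector over $C'$. Its coordinates in $S$ vanish, because our automorphisms fix $C_S$.

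So the $\dot\zeta_i$ form a bounded sequence in a finite dimensional $\Qp$-vector space, with mutual distances at least $1/p$. This is impossible.
\end{proof}

\emph{Proof of Theorem \ref{upper}.} Let $D:=\Dim M$. If $D=0$ we take the zero orbit, so assume that $D>0$. Choose a set $J$ of $D$ indices such that the $X_i$ with $i\in J$ are algebraically independent on a component of the support of $\gr M$.

Let $Q\in\Fp[X_i:i\in J]$ be non-zero and homogeneous of degree $s$. For large $n$, the symbol of $\theta_n(Q(T))$ is $Q^{p^n}$, which does not kill $\gr M$. So $\rho(Q(T))=s$. Applying (\ref{min}) to finite products of such elements, and using compactness, we find $x\in\Sigma$ with $v_x(Q(T))=\deg Q$ for all such $Q$.

Put $t_i:=x(T_i)$. Adjoin to the field of $x$ a variable $\tau$, with the Gauss valuation for which $v(\tau)=1$, and let $C$ be a completed algebraic closure of the result. Then the residues of the $t_i/\tau$, for $i\in J$, are algebraically independent over $\Fp$.

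The section $\xi_x$ is non-zero, and its generic orbit $O$ is a Galois-stable orbit in $\VV(M)\subseteq\NN$. Apply Proposition \ref{parameters}, taking $C_\emptyset$ to be the completed algebraic closure of $\Fp(\tau)$. The residue field of $C_S$ has transcendence degree at most $|S|$ over $\Fp$. Hence $D\leq|S|\leq\frac12\dim O$.\qed

\section{An Approximate Control Theorem}

We return to an arbitrary Lie algebra $\g$.

\subsection{A zero estimate}

\begin{proposition}\label{zero}
Let $z:\Zp^\ell\to(1+\m_C)^\ell$ be a continuous homomorphism, and suppose that the $\ell\times\ell$ matrix $\Xi$ of $\log[z]$ has non-zero determinant in $B$. Then there is a constant $c_0\geq1$ with the following property. If $K\geq1$, and $Q\in\OO_C[Z_1,\dots,Z_\ell]$ has a unit coefficient and degree less than $p^K$ in each variable, then
\[ v(Q(z(y)))\leq c_0K^\ell p^K\quad\text{for some }y\in\Zp^\ell. \]
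\end{proposition}

\begin{proof}
Identify $P_1^\ell$ with $(1+\m_C)^\ell$, and let $\mathbb B_r$ be the subgroup on which all $v(Z_i-1)\geq r$. Then $p\mathbb B_r=\mathbb B_{pr}$. The matrix $\Xi$ is an injection $\OO^\ell\to\OO(1)^\ell$, which we factor as
\[ \OO^\ell=\EE_0\subset\EE_1\subset\dots\subset\EE_\ell=\OO(1)^\ell, \]
with each quotient $\mathcal S_i:=\EE_{i+1}/\EE_i$ of length one. All slopes of the $\EE_i$ are non-negative. We will spread a lower bound for $v(Q)$ along this chain.

\emph{Step 1: a transversal disc.} Let $\FF$ be a bundle with all slopes positive, and let $\FF\to\mathcal S$ be a quotient of length one. Every non-zero quotient bundle of $\FF$ has degree at least $1$, so the kernel has non-negative slopes. By (F3), $H^0(\FF)\to H^0(\mathcal S)$ is onto.

As $H^1(\EE_i)=0$, the space $H^0(\EE_{i+1})$ maps onto $H^0(\mathcal S_i)$, which is infinite dimensional over $\Qp$. So some summand $\OO(\lambda)$ of $\EE_{i+1}$ with $\lambda>0$ maps onto $\mathcal S_i$. Choose $h$ with $1/h<\lambda$. Applying the previous paragraph to $\OO(-1/h)\otimes\OO(\lambda)$, we obtain a morphism $\iota:\OO(1/h)\to\EE_{i+1}$ which maps onto $\mathcal S_i$.

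The kernel of $\OO(1/h)\to\mathcal S_i$ has degree zero and non-negative slopes, so it is $\OO^h$. Identify $H^0(\OO(1/h))$ with $\m_C$ as in (F4). Then
\[ H^0(\EE_{i+1})=H^0(\EE_i)+\iota(\m_C),\qquad U:=\iota^{-1}H^0(\EE_i)\cong\Qp^h. \]

\emph{Step 2.} We claim that for each $r>0$ there are $r'>0$ and $c\geq2$ such that, for every $t>0$ and every polynomial $Q$ over $\OO_C$,
\begin{equation}\label{spread}
v(Q)\geq t\text{ on }H^0(\EE_i)\cap\mathbb B_{r'}\quad\Longrightarrow\quad v(Q)\geq\frac{t}{c\log(2+t)}\text{ on }H^0(\EE_{i+1})\cap\mathbb B_r.
\end{equation}
Write $\mathbb D_s$ for the disc $v(y)\geq s$. By the open mapping theorem, there is $s>0$ in the value group such that each $\eta\in H^0(\EE_{i+1})\cap\mathbb B_r$ can be written as $\eta_0+\iota(y_0)$, with $\eta_0\in H^0(\EE_i)$ and $y_0\in\mathbb D_s$. Choose $r'\leq r$ with $\iota(\mathbb D_s)\subseteq\mathbb B_{r'}$, and put $f(y):=Q(\eta_0+\iota(y))$.

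Let $N\geq0$ be least such that $p^Nr'\geq t$. The hypothesis gives $v(f)\geq t$ on the lattice $U_s:=U\cap\mathbb D_s$. Since $Q$ has integral coefficients, the same bound holds on $U_s+p^N\mathbb D_s$. With $q:=p^h$, this set is a union of $q^N$ discs $v(y-y_l)\geq q^Ns$, where the $y_l$ represent $U_s/p^NU_s$.

By (F4), there are $j\geq0$ and a polynomial $F$, of non-negative valuation on $\mathbb D_{s/2}$, such that $v(f^{p^j}-F)\geq p^jt$ on that disc. We may assume $F\neq0$. The Gauss valuation of $F$ on a disc $v(y-y')\geq s'$ inside $\mathbb D_{s/2}$ equals its Gauss valuation on $\mathbb D_{s/2}$ plus
\[ \sum_{a}\big(\min\{v(y'-a),s'\}-s/2\big), \]
where $a$ runs over the roots of $F$ in $\mathbb D_{s/2}$.

A root outside $\mathbb D_s$ contributes equally to $\mathbb D_s$ and to each of our small discs. A root $a\in\mathbb D_s$ contributes $s/2$ to $\mathbb D_s$. For $0\leq n\leq N$, the proportion of the $y_l$ with $v(y_l-a)\geq q^ns$ is at most $q^{-n}$. So the average contribution of $a$ to the small discs is at most $(N+1)qs$.

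Averaging over the small discs, we find that $p^jt$ is at most $2(N+1)q$ times the Gauss valuation of $F$ on $\mathbb D_s$. Hence $v(f(y_0))\geq t/(2(N+1)q)$, which proves (\ref{spread}).

\emph{Step 3.} Apply (\ref{spread}) for $i=\ell-1,\dots,0$, starting from $r=1$, and let $r_0$ be the last radius obtained. Choose $e\geq0$ with $H^0(\EE_0)\cap\mathbb B_{r_0}\subseteq p^{-e}\Xi\Zp^\ell$.

Suppose that $v(Q(z(y)))\geq t$ for all $y\in\Zp^\ell$. Then $Q(Z^{p^e})$ has valuation at least $t$ on $H^0(\EE_0)\cap\mathbb B_{r_0}$. So it has valuation at least $t/(c\log(2+t))^\ell$ on $\mathbb B_1$, where $c$ is the largest of the constants. But as a polynomial in the $Z_i-1$ it has a unit coefficient and total degree at most $\ell p^{K+e}$. Its Gauss valuation on $\mathbb B_1$ is therefore at most $\ell p^{K+e}$. Hence $t\leq\ell p^{K+e}(c\log(2+t))^\ell$, and so $t=O(K^\ell p^K)$.
\end{proof}

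\subsection{The adjugate identity}

From now on, fix a non-zero finitely generated $kG$-module $M$ and a point $x\in\Sigma_0$. Let $\ell$ be the rank of the alternating matrix $(\xi_x([e_i,e_j]))$ over the fraction field of $B$, and assume that $\ell>0$. After reordering the basis, the top left $\ell\times\ell$ minor is non-zero.

Proposition \ref{zero} applies to $z(y):=(x\langle[y,e_i]\rangle)_{i\leq\ell}$, for $y$ in the $\Zp$-span of $e_1,\dots,e_\ell$. Fix $K\geq1$, and put
\[ \kappa:=c_0K^\ell p^K,\qquad\Gamma:=\Big\{\sum_{i\leq\ell}\sigma_ie_i:\sigma_i\in\mathbb Z,\ 0\leq\sigma_i<p^K\Big\}. \]

\begin{lemma}\label{adjugate}
There are a finite set $\Gamma'\subseteq L$ and elements $a,c_{\sigma y}\in\Fp[\g]$, for $\sigma\in\Gamma$ and $y\in\Gamma'$, such that $A:=\rho(a)$ is finite, $\rho(c_{\sigma y})\geq A-\kappa-3$, and
\[ \sum_{y\in\Gamma'}c_{\sigma y}\langle[y,\sigma']\rangle=\begin{cases}a&\sigma'=\sigma,\\0&\sigma'\in\Gamma\setminus\{\sigma\}.\end{cases} \]
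\end{lemma}

\begin{proof}
Consider the row vectors $R_y:=(x\langle[y,\sigma]\rangle)_{\sigma\in\Gamma}$. By Proposition \ref{zero}, for every column vector $\beta\in C^\Gamma$ there is $y$ with $v(R_y\beta)\leq\kappa+\min_\sigma v(\beta_\sigma)$. In particular, the $R_y$ span $C^\Gamma$.

Choose $|\Gamma|$ of these rows, indexed by $\Gamma'$, whose determinant has valuation within $1$ of the infimum. By Cramer's rule, each $R_y$ is a combination of the chosen rows with coefficients of valuation at least $-1$. So if $\beta$ is a column of the inverse of the chosen matrix, then $v(R_y\beta)\geq-1$ for all $y$. Hence the entries of $\beta$ have valuation at least $-\kappa-1$.

Let $\Delta$ be the determinant of $(\langle[y,\sigma]\rangle)_{y\in\Gamma',\sigma\in\Gamma}$, and let $\Delta_{\sigma y}$ be the entries of its adjugate. Then $s:=v_x(\Delta)$ is finite, and $x$ lies in the open set
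\[ \mathcal U:=\{x'\in\Sigma_0:v_{x'}(\Delta)<s+1\text{ and }v_{x'}(\Delta_{\sigma y})>s-\kappa-2\text{ for all }\sigma,y\}. \]
By minimality of $\Sigma_0$, there is $f\in\Fp[\g]$ with $\rho(f)$ finite whose valuation on the compact set $\Sigma_0\setminus\mathcal U$ is everywhere greater than $\rho(f)$. Replacing $f$ by a power, we may assume that it is at least $\rho(f)+s$ there.

The minimum $\rho(f)$ is attained on $\mathcal U$, so $\rho(f\Delta)\leq\rho(f)+s+1$. Taking minima over $\Sigma_0$ gives $\rho(f\Delta_{\sigma y})\geq\rho(f)+s-\kappa-2$. Put $a:=f\Delta$ and $c_{\sigma y}:=f\Delta_{\sigma y}$.
\end{proof}

Choose the following integers, in order:
\begin{itemize}
\item $K'$, least such that $p^{K'-1}\geq2(\kappa+5)$; note that $K'=K+O(\log K)$;
\item $m\geq0$, such that $a$ and the $c_{\sigma y}$ are supported on $p^{-m}L$;
\item $j\geq K'$, such that $p^{j-m}\geq4(A+1)$;
\item $n_0\geq j+m$, such that $p^{n_0-2m-1}\geq p^{K'}+2(A+1)$.
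\end{itemize}
Put $\alpha:=\theta_{n_0}(a)\in kG_j$, $\ u:=p^{n_0}(A+1)$, and $\partial:=\ad\alpha$. By Lemma \ref{comm}($iii$), $\partial$ raises degrees in $kG_j$ by at least $2u$.

\subsection{Localisation}

We need to divide by $\alpha$, but $\alpha$ need not be regular on $\gr M$. We therefore enlarge the filtration. Define
\[ Z_n^t:=\sum_{i=0}^n\alpha^{n-i}F^{t+iu}M,\qquad E^t:=\{y\in M:\alpha^ny\in Z_n^t\text{ for some }n\geq0\}. \]
Since $\alpha Z_n^t\subseteq Z_{n+1}^t$, the condition on $y$ persists for larger $n$. So $E^t$ is a subspace containing $F^tM$.

\begin{lemma}\label{local}
i. If $\lambda\in kG_j$ and $\op(\partial^l\lambda)\geq s+lu$ for all $l\geq0$, then $\lambda E^t\subseteq E^{t+s}$. In particular, each $E^t$ is a $kG_j$-submodule.

ii. If $\alpha y\in E^{t+u}$, then $y\in E^t$.

iii. $E^{t_0}\neq M$, where $t_0:=dp^j+1$.
\end{lemma}

\begin{proof}
$i$. The identity $\lambda\alpha^n=\sum_l(-1)^l\binom nl\alpha^{n-l}\partial^l(\lambda)$ shows that $\lambda Z_n^t\subseteq Z_n^{t+s}$. If $n$ is a power of $p$, then $\alpha^n\lambda=\lambda\alpha^n+\partial^n(\lambda)$. Here $\partial^n(\lambda)M\subseteq F^{2nu}M$, which lies in $Z_n^{t+s}$ once $nu\geq t+s$. The claim follows by taking $n$ large.

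$ii$. This holds because $Z_n^{t+u}\subseteq Z_{n+1}^t$.

$iii$. Suppose that $E^{t_0}=M$. As $M$ is finitely generated over $kG_j$, the proof of $i$ gives a single $n_1$ with $\alpha^{n_1}M\subseteq Z_{n_1}^{t_0}$. Put $\phi(n):=\sup\{s:\alpha^nM\subseteq F^sM\}$. By Lemma \ref{comm}($ii$) and the identity $\alpha^n\mu=\sum_l\binom nl\partial^l(\mu)\alpha^{n-l}$, we have
\begin{equation}\label{push}
\alpha^nF^sM\subseteq\sum_{l=0}^nF^{s-dp^j+lu+\phi(n-l)}M.
\end{equation}
For $n\geq n_1$ we have $\alpha^nM\subseteq\sum_{i\leq n_1}\alpha^{n-i}F^{t_0+iu}M$, so (\ref{push}) gives
\[ \phi(n)\geq1+\min_{0\leq i\leq n}\,(iu+\phi(n-i)). \]
If $\phi(n)$ is finite, the minimum cannot occur at $i=0$. By induction, $\phi(n)\geq(n-n_1)u$ for all $n$. So (\ref{push}) gives $\op(\alpha^n)\geq(n-n_1)u-dp^j$.

Now take $n=p^i$. By Lemma \ref{theta}($ii$) and the choice of $n_0$, the element $\alpha^{p^i}-\theta_{n_0+i}(a)$ has degree at least $p^iu$. Hence $\rho(a)\geq p^{-n_0}u=A+1$, a contradiction.
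\end{proof}

\subsection{Separation of cosets}

Let $\mathcal A(t):=\{\lambda\in kG_j:\lambda M\subseteq E^t\}$. This is a two-sided ideal of $kG_j$, containing every element of degree at least $t$. The next proposition says that, along $\Gamma$, these ideals are controlled by deeper subgroups, at the cost of halving $t$.

\begin{proposition}\label{control}
There is a constant $t_1$ with the following property. Let $i\geq j$ and $t\geq t_1p^i$, and suppose that
\[ \lambda=\sum_{\sigma\in\Gamma}\lambda_\sigma\exp(p^i\sigma)\in\mathcal A(t),\qquad\text{with all }\lambda_\sigma\in kG_{i+K'}. \]
Then $\lambda_\sigma\in\mathcal A(t/2)$ for every $\sigma\in\Gamma$.
\end{proposition}

\begin{proof}
Let $n$ be least such that $p^{n+K'}\geq t$. Taking $t_1$ large, we may assume that $n-i\geq n_0$, and that $\op(\theta_nc_{\sigma y})\geq s:=p^n(A-\kappa-4)$ for all $\sigma,y$.

For $y\in\Gamma'$, put $g:=\exp(p^{n-i}y)\in G_j$. Modulo $G_{n+K'}$, both $g$ and $G_n$ commute with $G_{i+K'}$. Since $i\geq K'$ and $n-i\geq K'$, we also have
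\[ g\exp(p^i\sigma)g^{-1}\equiv\exp(p^n[y,\sigma])\exp(p^i\sigma)\pmod{G_{n+K'}}. \]
Now $g\lambda g^{-1}\in\mathcal A(t)$, and the errors have degree at least $p^{n+K'}\geq t$. So
\begin{equation}\label{system}
\sum_{\sigma'\in\Gamma}\theta_n\langle[y,\sigma']\rangle\,\lambda_{\sigma'}\exp(p^i\sigma')\in\mathcal A(t)\quad\text{for all }y\in\Gamma'.
\end{equation}

For $l\geq1$, Lemma \ref{comm}($iii$) gives $\deg\partial^l(\theta_nc_{\sigma y})\geq p^{n+n_0-2m}+2(l-1)u\geq s+lu$. So by Lemma \ref{local}($i$), left multiplication by $\theta_nc_{\sigma y}$ maps $\mathcal A(t)$ into $\mathcal A(t+s)$.

Multiply (\ref{system}) by $\theta_nc_{\sigma y}$ and sum over $y$. By Lemmas \ref{adjugate} and \ref{theta}, the result is $\alpha^{p^{n-n_0}}\lambda_\sigma\exp(p^i\sigma)$, up to an error of degree at least
\[ p^{n+n_0-2m-1}\geq p^{n+K'}+p^nA\geq t+s. \]
Hence $\alpha^{p^{n-n_0}}\lambda_\sigma\in\mathcal A(t+s)$. Applying Lemma \ref{local}($ii$) $p^{n-n_0}$ times gives $\lambda_\sigma\in\mathcal A(t-p^n(\kappa+5))$. Finally, $p^n(\kappa+5)<tp^{1-K'}(\kappa+5)\leq t/2$.
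\end{proof}

\emph{Proof of Theorem \ref{lower}.} We may assume that $M\neq0$. Let $D:=\Dim M$, and keep the notation above. For $s\geq1$, put $t:=2^s\max\{t_0,t_1\}p^{j+sK'}$, and consider the $|\Gamma|^s$ products
\[ \exp(p^{j+(s-1)K'}\sigma_{s-1})\cdots\exp(p^{j+K'}\sigma_1)\exp(p^j\sigma_0),\qquad\sigma_0,\dots,\sigma_{s-1}\in\Gamma. \]
Suppose that a $k$-linear combination of them lies in $\mathcal A(t)$. By $s$ applications of Proposition \ref{control}, each coefficient lies in $\mathcal A(t_0)$, and so is zero by Lemma \ref{local}($iii$).

Since $F^tM\subseteq E^t$, these products therefore act as linearly independent operators on $M/F^tM$. It follows that
\[ p^{\ell Ks}\leq(\dim_kM/F^tM)^2=O\big((2p^{K'})^{2Ds}\big)\quad\text{as }s\to\infty. \]
Hence $\ell K\leq2D(K'+1)$. This holds for every $K$, and $K'/K\to1$, so $\ell\leq2D$.

The point $x\in\Sigma_0$ was arbitrary. So by Lemma \ref{criterion}(b), every minor of size $2D+1$ of the matrix $([e_i,e_j])$ over $S(\g)$ lies in $I(M)$. The rank of this matrix at a point of $\g^*$ is the dimension of the coadjoint orbit through that point, and the theorem follows.\qed

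\begin{thebibliography}{99}

\bibitem{Ard} K. Ardakov. Prime ideals in nilpotent Iwasawa algebras. \emph{Invent. Math.} 190 (2012), 439--503.

\bibitem{AB} K. Ardakov and K. A. Brown. Ring-theoretic properties of Iwasawa algebras: a survey. \emph{Doc. Math.}, Extra Vol. Coates (2006), 7--33.

\bibitem{AW} K. Ardakov and S. Wadsley. On irreducible representations of compact $p$-adic analytic groups. \emph{Ann. of Math.} 178 (2013), 453--557.

\bibitem{Berk} V. Berkovich. \emph{Spectral theory and analytic geometry over non-Archimedean fields}. Amer. Math. Soc., 1990.

\bibitem{Bern} I. N. Bernstein. The analytic continuation of generalized functions with respect to a parameter. \emph{Funct. Anal. Appl.} 6 (1972), 273--285.

\bibitem{BHHMS} C. Breuil, F. Herzig, Y. Hu, S. Morra and B. Schraen. Gelfand--Kirillov dimension and mod $p$ cohomology for $GL_2$. \emph{Invent. Math.} 234 (2023), 1--128.

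\bibitem{CEGGPS} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v{s}k\=unas and S. W. Shin. Patching and the $p$-adic local Langlands correspondence. \emph{Camb. J. Math.} 4 (2016), 197--287.

\bibitem{CM} D. Collingwood and W. McGovern. \emph{Nilpotent orbits in semisimple Lie algebras}. Van Nostrand Reinhold, 1993.

\bibitem{DDMS} J. Dixon, M. du Sautoy, A. Mann and D. Segal. \emph{Analytic pro-$p$ groups}, second edition. Cambridge University Press, 1999.

\bibitem{DPS1} G. Dospinescu, V. Pa\v{s}k\=unas and B. Schraen. Infinitesimal characters in arithmetic families. arXiv:2012.01041.

\bibitem{DPS2} G. Dospinescu, V. Pa\v{s}k\=unas and B. Schraen. Gelfand--Kirillov dimension and the $p$-adic Jacquet--Langlands correspondence. arXiv:2201.12922.

\bibitem{FF} L. Fargues and J.-M. Fontaine. Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique. \emph{Ast\'erisque} 406 (2018).

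\bibitem{FS} L. Fargues and P. Scholze. Geometrization of the local Langlands correspondence. arXiv:2102.13459.

\bibitem{Jones} A. Jones. Completed group algebras of abelian-by-procyclic groups. arXiv:1811.12842.

\bibitem{Laumon} G. Laumon. Un analogue global du c\^one nilpotent. \emph{Duke Math. J.} 57 (1988), 647--671.

\bibitem{MW} C. M\oe glin and J.-L. Waldspurger. Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques. \emph{Math. Z.} 196 (1987), 427--452.

\bibitem{Pan} D. Panyushev. Rationality of singularities and the Gorenstein property for nilpotent orbits. \emph{Funct. Anal. Appl.} 25 (1991), 225--226.

\bibitem{ST} P. Schneider and J. Teitelbaum. Algebras of $p$-adic distributions and admissible representations. \emph{Invent. Math.} 153 (2003), 145--196.

\bibitem{Sor} R. Sorgdrager. Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $GL_2$ and quaternion units. arXiv:2602.08856.

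\bibitem{Tim} J. Timmins. The canonical dimension of modules for Iwasawa algebras. \emph{Selecta Math.} (2026).

\bibitem{Vogan} D. Vogan. Gelfand--Kirillov dimension for Harish-Chandra modules. \emph{Invent. Math.} 48 (1978), 75--98.

\bibitem{Zhao} J. Zhao, with an appendix by Y. Hu. Ramified tori and Gelfand--Kirillov dimension of mod $p$ representations. arXiv:2611.04350.

\end{thebibliography}

\end{document}
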